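# A self-bound dilute Bose liquid: Petrov's formula for the two-component Bose–Hubbard model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two species of bosons on $\mathbb Z^3$, with an on-site repulsion between like particles and an on-site attraction between unlike particles. For every sufficiently small fixed repulsion, we show that the system binds exactly when the sum of the two scattering lengths is negative. Near this threshold we determine the binding energy per particle, the equilibrium density and the equation of state in the thermodynamic limit. They agree with Petrov's prediction of an arbitrarily dilute liquid stabilized by the Lee–Huang–Yang energy.

## 1 Introduction

In an ordinary liquid, the distance between particles is comparable to the range of their interaction. In 2015, Petrov [21] predicted a different kind of liquid. Consider two bosonic species of mass $1/2$, with scattering length $\mathfrak a_+>0$ between like particles and $\mathfrak a_-<0$ between unlike particles. Set
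$$g=2\pi(\mathfrak a_+-\mathfrak a_-),\qquad \gamma=-2\pi(\mathfrak a_++\mathfrak a_-).$$
For $0<\gamma\ll g$, the calculations of Lee–Huang–Yang [12] and Larsen [10] suggest that a homogeneous mixture of total density $\rho$ has energy density
$$-\gamma\rho^2+\frac{16}{15\pi^2}(g\rho)^{5/2}.\tag{1.1}$$
The first term alone would cause a collapse. Petrov observed that the second term stops it at the density
$$\rho_*=\frac{25\pi^4}{64}\,\frac{\gamma^2}{g^5},\tag{1.2}$$
where the energy per particle takes its minimal value $-\gamma\rho_*/3$. Droplets of such a liquid have since been observed [4, 23]. One-dimensional lattice versions are discussed in [18].

A proof has to deal with two difficulties. The Lee–Huang–Yang term is no longer a correction, so contributions of order $g\rho^2$ must be cancelled exactly. Moreover, the density is not prescribed. An attractive system can lower its energy by clustering, so denser states must be excluded on every length scale.

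For repulsive gases, the leading order of the energy is due to Dyson [7] and Lieb–Yngvason [14]; see [17] for the Bose–Hubbard model. The Lee–Huang–Yang term was derived in [25, 9], and the upper bound was extended to hard spheres and general repulsive potentials in [2, 3]. Repulsive mixtures are treated in [16, 20]. For potentials with a small negative part, the leading order was obtained in [11, 26]. The closest rigorous results on binding concern the two-component charged gas [6, 13, 24], which collapses. We are not aware of an earlier derivation of (1.2) from a many-body Hamiltonian.

Here we prove Petrov's prediction for the two-component Bose–Hubbard model. A particle has a position $x\in\mathbb Z^3$ and a species $\sigma=\pm1$. The Hamiltonian is
$$H=\sum_i D_{x_i}+\sum_{i<j}U_{\sigma_i\sigma_j}\,\delta_{x_i,x_j},\qquad (Df)(x)=\sum_{x'\sim x}\big(f(x)-f(x')\big),$$
where $U_+>0>U_-$ and the index $\sigma_i\sigma_j$ is a product. Let $\hat D(p)=2\sum_k(1-\cos p_k)$ and $G_0=\int \hat D^{-1}$. Momentum integrals are taken over $[-\pi,\pi]^3$ with the measure $dp/(2\pi)^3$. The scattering lengths are given by
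$$g_\pm:=4\pi\mathfrak a_\pm=\frac{v_\pm}{1+v_\pm G_0},\qquad v_\pm=U_\pm/2 .$$
Thus $g_\pm=\pm g-\gamma$, and $\gamma\downarrow0$ as $U_-\uparrow U_c:=-U_+/(1+U_+G_0)$.

Let $E_N$ be the bottom of the spectrum for $N$ bosons on $\mathbb Z^3$, minimized over the numbers of particles of each species. By subadditivity,
$$e_*:=\lim_{N\to\infty}E_N/N=\inf_N E_N/N .$$
On a cube of side $L$ we keep only the bonds inside the cube. Let $e_L(\rho)$ be the least energy per site among states on Fock space with mean density $\rho$. This function is convex, and removing bonds shows that $e_{2L}\ge e_L$. We set $e(\rho)=\lim_k e_{2^k}(\rho)$.

**Theorem 1.1.** *There is $U_0>0$ such that the following holds for every fixed $U_+\in(0,U_0)$. If $U_-\ge U_c$, then $E_N=0$ for all $N$. As $U_-\uparrow U_c$:*

*(i) The binding energy is $e_*=-\big(\frac13+o(1)\big)\gamma\rho_*$.*

*(ii) For every $s>0$,*
$$\frac{e(s\rho_*)}{\gamma\rho_*^2}\longrightarrow\begin{cases}-s/3,& s\le1,\\ -s^2+\frac23s^{5/2},& s\ge1.\end{cases}$$

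*(iii) There are lengths $\ell$ with $g\rho_*\ell^2\to\infty$ that have the following property. Tile $\mathbb Z^3$ by cubes of side $\ell$, and take any normalized $N$-particle states with energy $(1+o(1))e_*N$. For every $\epsilon>0$, the expected fraction of particles in cubes whose density differs from $\rho_*$ by more than $\epsilon\rho_*$ tends to zero.*

**Remark.** The coupling $U_+$ does not tend to zero, and (1.2) contains the exact scattering lengths. The linear part in (ii) corresponds to the coexistence of liquid and vacuum.

**Remark.** We do not treat continuum models, unequal masses or strong coupling. The lattice lets us cut the system without cutting interactions, and the smallness of $U_+$ excludes bound clusters of a few particles. We also do not derive the shape of finite droplets.

Our starting point is an idea of Basti, Brooks, Cenatiempo, Olgiati and Schlein [2]. If a Jastrow factor is applied to a coherent state, the resulting normalized vector satisfies
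$$a_x\Psi=\sqrt\rho\,J(x)\Psi ,\tag{1.3}$$
where $J(x)$ is the product of the pair factors that involve $x$. The same vector appears on both sides. Energies and local moments can therefore be computed in an arbitrarily large box, without expanding a normalization constant.

We use this idea twice. For the upper bound, we build a state that satisfies (1.3) with a bounded $J(x)$, although the pair factors are long-ranged and partly larger than one. For the lower bound, we write $a_x\Psi=J(x)\Phi_x$ for the true ground state. The energy then contains a non-negative term $\mathcal D$ that measures how much $\Phi_x$ depends on $x$. Wherever the trial state computation uses (1.3), it can be repeated for the ground state with an error controlled by $\mathcal D$.

This requires $J(x)$ to be close to one with high probability, which we prove by induction on the length scale. Energy bounds on small cubes, stable under external fields, give a many-body Hardy inequality and concentration estimates on a larger cube. These give the energy bound on the larger cube. At each scale, cubes that are too dense are excluded by the Lee–Huang–Yang term of the previous scales.

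Several tools are classical. The reduction to one particle in the field of the others goes back to [7], the splitting of crowded cubes to [8, 15], and the exponential weights to Agmon [1]. For a positive wave function, (1.3) amounts to the Georgii–Nguyen–Zessin equation [19]. The moment bounds in Section 4.2 are modelled on [2, Section 4] and on Stein's method [5].

In Section 2 we define the Jastrow factor and state the two energy bounds. They imply Theorem 1.1, as shown in Section 3. Section 4 contains the a-priori estimates, and the energy is computed in Section 5.

## 2 The Jastrow Factor and the Trial State

We write $\langle x\rangle=1+|x|$, and $\nabla$ denotes differences along bonds. Given a length $\ell\ge1$, we put
$$M=\ell/g,\qquad d=\ell M^{-1/3}=gM^{2/3},\qquad\text{so that}\quad \ell^2/d^3=1/g .$$
When $\ell$ is close to the healing length $(g\rho)^{-1/2}$, a cube of side $\ell$ contains roughly $M$ particles, at mutual distance $d$.

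We fix a small number $\alpha>0$. We then choose constants $C_0,C_1,m_0,g_0$, in this order, and assume $g\le g_0$. Since $M\ge1/g_0$, we may take $M$ as large as needed. The notation $X\lessapprox Y$ means $X\le M^{K\alpha}Y$, with a numerical constant $K$ independent of $\alpha$. It absorbs constants and logarithms.

The lattice Lee–Huang–Yang energy is
$$\mathcal B(t)=\frac12\int\Big(\sqrt{\hat D^2+4t\hat D}-\hat D-2t+\frac{2t^2}{\hat D}\Big).$$
The integrand is positive and at most $C\min(t^2/\hat D,t^3/\hat D^2)$. By scaling and dominated convergence,
$$0<\mathcal B(t)\le C\min(t^2,t^{5/2}),\qquad \mathcal B(t)=\Big(\frac{16}{15\pi^2}+o(1)\Big)t^{5/2}\quad(t\to0).\tag{2.1}$$

Let $\rho>0$, with $g\rho\lessapprox\ell^{-2}$ and $0\le\gamma\lessapprox g^2/\ell$. The function
$$\hat u(\lambda)=\frac1{2\rho}\Big(\sqrt{1+4g\rho/\lambda}-1\Big)$$
solves $\lambda(\hat u+\rho\hat u^2)=g$. We define an operator $u$ on $\ell^2(\Lambda)$ in two settings.

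* **(N)** $\Lambda$ is a cube of side $\ell$. We set $u=\hat u(D)$ on functions with zero sum and $u=0$ on constants. We let $\delta(y)$ be the distance from $y$ to $\mathbb Z^3\setminus\Lambda$.
* **(P)** $\Lambda$ is a torus of side $L\ge\ell^2$, with $\ell=\rho^{-1/2-\alpha}$. We set $u=\hat u(D+\ell^{-2})$ and $\delta(y)=\ell$. Here $g$ stays in a compact subset of $(0,g_0]$, constants may depend on this subset, and $\rho$ is small.

In both settings we put $W=g-Du$, $W_1=W-\rho Du^2$ and $T=2\rho u(1+2\rho u)^{-1}$. The following lemma is proved in Appendix A.

**Lemma 2.1.**

*(a) For $k,k'\in\{0,1\}$,*
$$|\nabla_x^k\nabla_y^{k'}u(x,y)|\le \frac{Cg\,e^{-c|x-y|/\ell}}{\langle x-y\rangle^{1+k+k'}},\qquad |W(x,y)|+|W_1(x,y)|\lessapprox \frac{g\,e^{-c|x-y|/\ell}}{\ell^{2}\langle x-y\rangle}.$$

*(b) In (N), $W_1(x,y)=g\ell^{-3}$. In (P), $W_1=g(1+\ell^2D)^{-1}$.*

*(c) $T$ coincides with a function of $D$ whose kernel is non-negative with row sums at most one. In (N), this holds on functions with zero sum.*

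*(d) We have $|gG_0-u(y,y)|\le Cg(\sqrt{g\rho}+1/\delta(y))$ and*
$$\big|g^2G_0-(Du^2)(y,y)-\rho^{-2}\mathcal B(g\rho)\big|\le Cg^2/\delta(y).$$

*(e) In (N), $(D+\ell^{-2})^{-1}(x,y)\le C/\langle x-y\rangle$. Let $R(x)=r+|x-x_0|$ with $r\ge1$ and $x_0\in\Lambda$. Suppose $|F|+R|\nabla F|\le R^{-k}$, and let $\bar F$ be the mean of $F$. Then $F-\bar F=\nabla^*b$, where $|b|+R|\nabla b|$ is at most $C_kR^{1-k}$ if $2\le k<3$, and at most $Cr^{-1}R^{-2}$ if $k=4$.*

*(f) In (P), let $\chi=u^{1/2}\exp(-M^{8/5}D)$ and $u_s=u-\chi^2$. As convolution kernels,*
$$|\nabla^k\chi(x)|\le \frac{Ce^{-c|x|/\ell}}{(M^{4/5}+|x|)^{2+k}}\quad(k=0,1),\qquad |u_s(x)|\le \frac{Cg\,e^{-c|x|/\ell}}{\langle x\rangle},\qquad \|u_s\|_1\le CM^{8/5}.$$

For a configuration $Y=(y_j,\sigma_j)_j$, we put
$$q=\sum_j\sigma_j1_{y_j},\qquad \phi=uq,\qquad u_j=u(\cdot,y_j),\qquad W_j=W(\cdot,y_j).$$
An additional particle of species $\sigma$ is assigned the operator and the Jastrow factor
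$$h_\sigma=D+\sum_jv_{\sigma\sigma_j}1_{y_j},\qquad \psi_\sigma=\prod_jf_j,\qquad f_j=1-\sigma\sigma_ju_j .$$
The Hamiltonian $H$ is the sum over $i$ of $h_{\sigma_i}$ acting on $x_i$, with $Y$ the configuration of the other particles.

**Lemma 2.2.** *We have $h_\sigma\psi_\sigma=(\sigma Wq+P_1+P_2)\psi_\sigma$, where*
$$P_1=\sum_j\epsilon_j1_{y_j},\qquad \epsilon_j=v_{\sigma\sigma_j}-\frac{\sigma\sigma_jg}{f_j(y_j)},$$
$$P_2(x)=\sum_j\frac{W_ju_j}{f_j}(x)-\sum_{x'\sim x}\Big(\prod_j(1+\xi_j)-1-\sum_j\xi_j\Big),\qquad \xi_j=\frac{f_j(x')}{f_j(x)}-1 .$$

*Proof.* We have $D\psi_\sigma/\psi_\sigma=\sum_{x'}(1-\prod_j(1+\xi_j))$. The part linear in the $\xi_j$ is $\sum_jDf_j/f_j$. Now insert $Df_j=\sigma\sigma_j(W_j-g1_{y_j})$ and $1/f_j=1+\sigma\sigma_ju_j/f_j$. ∎

Next we define the trial state, in the setting (P). We modify the Jastrow factor in two ways, so that adding a particle multiplies it by a bounded amount.

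First, let $\tilde u(x)=(|u_s(x)|+g1_0(x))\,1(|x|\le\ell M^\alpha)$. We call $Y$ *allowed* if $\sum_j\tilde u(y-y_j)\le1$ for all $y$. An allowed configuration has at most $1/g$ particles per site, and hence $\sum_j|u_s(y-y_j)|\le2$. Its subconfigurations are allowed.

Second, let $\zeta=\chi q$, let $\zeta_c$ be $\zeta$ truncated to the interval $[-1/\ell,1/\ell]$, and let $\Xi(s)=\frac12(|s|-1/\ell)_+^2$. Note that $\Xi'(\zeta)=\zeta-\zeta_c$. On the Fock space over $\ell^2(\Lambda\times\{\pm1\})$ we define
$$\Psi^{(n)}(Y)=\frac1Z\sqrt{\frac{(\rho/2)^n}{n!}}\;1(Y\text{ allowed})\;e^{\sum_y\Xi(\zeta(y))}\prod_{j<k}\big(1-\sigma_j\sigma_ku(y_j,y_k)\big),\tag{2.2}$$
with $Z$ chosen so that $\|\Psi\|=1$. We write $\mathbb E$ for the expectation with respect to $|\Psi|^2$.

**Lemma 2.3.** *We have $a_{x,\sigma}\Psi=\sqrt{\rho/2}\,J_\sigma(x)\Psi$, where $J_\sigma(x)$ is multiplication by*
$$\Theta(x)\,\psi_\sigma(x)\exp\sum_y\big[\Xi(\zeta(y)+\sigma\chi(y-x))-\Xi(\zeta(y))\big].\tag{2.3}$$
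*Here $\Theta(x)\in\{0,1\}$ indicates whether $Y$ remains allowed when a particle is added at $x$. Consequently, for every $F$,*
$$\mathbb E\sum_jF(y_j,\sigma_j;Y\setminus j)=\frac\rho2\sum_{x,\sigma}\mathbb E\big[J_\sigma(x)^2F(x,\sigma;Y)\big].\tag{2.4}$$
*Moreover, $J_\sigma=\Theta\exp(-\sigma\chi\zeta_c+e_\sigma)\le C$, where $e_\sigma\le C$ and*
$$|e_\sigma(x)|\le C\mathcal E(x),\qquad \mathcal E(x)=\sum_j\big(|u_s(x-y_j)|+u_j(x)^2\big)+M^{-4/5}.\tag{2.5}$$

*Proof.* The first two statements follow by comparing $\Psi^{(n+1)}$ with $\Psi^{(n)}$. Since $0\le\Xi''\le1$, the exponent in (2.3) differs from $\sigma\chi(\zeta-\zeta_c)$ by at most $\|\chi\|_2^2\le CM^{-4/5}$. We also have $-C\sum_ju_j^2\le\log\psi_\sigma+\sigma\phi\le0$ and $\phi=u_sq+\chi\zeta$. Finally, $|u_sq|\le2$ and $|\chi\zeta_c|\le\|\chi\|_1/\ell\le C$. ∎

**Proposition 2.4.** *In the setting (P), let $0\le\gamma\le C\sqrt\rho$. Uniformly in $L$, the state (2.2) has density $\rho'=\rho(1+O(\rho^\alpha))$, and*
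$$L^{-3}\langle\Psi,H\Psi\rangle\le\mathcal B(g\rho)-\gamma\rho^2+C\rho^{5/2+\alpha}.$$

For the induction, the lower bound has to include external fields. Let $b=(b_+,b_-)$ be a pair of functions on the bonds of a cube of side $\ell$. We call $b$ *$B$-admissible* if $|b_\sigma|\le B$ and $|\nabla b_\sigma|\le B/\ell$, and we set
$$H^b=H+\sum_i(\nabla^*b_{\sigma_i})(x_i).$$
In lower bounds the species $\sigma_1,\dots,\sigma_n$ are arbitrary, no symmetry is imposed, and all side lengths are powers of two.

**Proposition 2.5.** *Consider $n$ particles in a cube of side $\ell\ge2$, and put $t=gn/\ell^3$. Assume*
$$0\le\gamma\le g^2\min\{1/100,\ \ell^{-1+\alpha}\},\qquad B^2\le g\ell^{-3+3\alpha},\tag{2.6}$$
*and $t\le t_\ell:=C_1\ell^{-2+2\alpha}$. Then, for every $B$-admissible $b$,*
$$H^b\ge\ell^3\mathcal B(t)-\frac{\gamma n^2}{\ell^3}-C_0n\Big(\frac{gt\log\ell}{\ell}+\frac g{\ell^3}+B^2\Big).\tag{2.7}$$
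*The constant $C_0$ does not depend on $C_1$.*

## 3 Proof of Theorem 1.1

We first remove the restriction on the number of particles.

**Lemma 3.1.** *Assume (2.6), and assume that Proposition 2.5 holds for all sides up to $\ell$. If $C_1$ is large enough, then for every $n$ and every $B$-admissible $b$,*
$$H^b\ge-Cn\big(B^2+g\ell^{-3+3\alpha}\big).\tag{3.1}$$
*If $t>t_\ell$ and $t_\ell\le1$, then also $H\ge c_1ng\,t_\ell^{3/2}$ for a constant $c_1>0$.*

*Proof.* For real numbers $\varphi,\varphi',b$ we have
$$(\varphi'-\varphi)^2+b(\varphi'^2-\varphi^2)+\tfrac12b^2(\varphi^2+\varphi'^2)\ge0 .\tag{3.2}$$
Let $\tilde H$ be obtained from $H^b+C_0nB^2$ by adding the last term of (3.2) for every particle and every bond. These terms total at most $3nB^2$. Removing bonds lowers $\tilde H$. Hence $\tilde H$ is bounded below by the sum of its ground state energies on subcubes, minimized over the distribution of the particles.

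Since $v_\pm\ge g_\pm+\frac12G_0g_\pm^2$ and $G_0\ge1/6$, we have $v_++v_-\ge cg^2$. If the site $x$ carries $n_x$ particles, its interaction energy is
$$\tfrac12(v_++v_-)n_x^2+\tfrac12(v_+-v_-)q(x)^2-v_+n_x\ge cg^2n_x^2-2gn_x .$$
Thus $\tilde H\ge ng(ct-2)$. In particular, there is a constant $t_0\ge1$ such that $\tilde H\ge ng$ whenever $t\ge t_0$. We take $C_1\ge t_0$.

Consider next a cube of side $s\le\ell$ with $t\le\min(t_0,t_s)$. By (2.1), $\mathcal B(t)\ge ct^{5/2}$ for $t\le t_0$. From (2.7), or from the on-site bound if $s=1$, we get
$$\tilde H\ge ng\big(ct^{3/2}-Cts^{-1+\alpha}-Cs^{-3}\big).$$
Using $ng=ts^3$, this gives
$$\tilde H\ge-Cngs^{-3+3\alpha},\qquad \tilde H\ge\tfrac c2\,ngt^{3/2}-Cs^{-2+5\alpha},\tag{3.3}$$
with constants independent of $C_1$.

In the remaining case $t_s<t<t_0$, we claim that $\tilde H\ge c_1ngt_s^{3/2}$. This case does not occur for $s=1$, and we argue by induction. Split the cube into eight. The subcubes whose density is at least half that of the cube contain at least $n/2$ particles.

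If $c_1$ is small, such a subcube with $n'$ particles has energy at least $4c_1n'gt_s^{3/2}-Cs^{-2+5\alpha}$. Depending on its density, this follows from $\tilde H\ge n'g$, from (3.3), or from the induction hypothesis and $t_{s/2}^{3/2}\ge4t_s^{3/2}$. Every other subcube has energy at least $-Cs^{-2+5\alpha}$. Since $ngt_s^{3/2}\ge C_1^{5/2}s^{-2+5\alpha}$, the claim follows for large $C_1$. The three cases together prove the lemma. ∎

*Proof of Theorem 1.1.* Let $\mathfrak p(s)=-s+\frac23s^{3/2}$, so that (1.1) equals $\gamma\rho_*^2\,s\,\mathfrak p(s)$ at $\rho=s\rho_*$. The function $\mathfrak p$ has its unique minimum $-1/3$ at $s=1$.

Choose a power of two $\ell$ with $\gamma\asymp g^2\ell^{-1+\alpha/2}$. Then $g\rho_*\asymp\ell^{-2+\alpha}$ and $\gamma\rho_*\asymp g\ell^{-3+3\alpha/2}$. Put $s=n/(\rho_*\ell^3)$ and $b=0$.

For $t\le t_\ell$, the error in (2.7) is $o(1)(1+s)\gamma\rho_*n$, and the asymptotics in (2.1) apply uniformly because $t_\ell\to0$. For $t>t_\ell$, we use Lemma 3.1 and $gt_\ell^{3/2}/(\gamma\rho_*)\to\infty$. For every fixed $A>0$ we obtain, on a cube of side $\ell$ and uniformly in $n$,
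$$H\ge\gamma\rho_*\,n\big(\min\{\mathfrak p(s),A\}-o(1)\big).\tag{3.4}$$

Removing the bonds between the cubes of a tiling gives the lower bound in (i). For (ii), the claimed limit is the convex envelope of $s\,\mathfrak p(s)$. Each of its tangent lines lies below $s\min\{\mathfrak p(s),A\}$ if $A$ is large. Hence (3.4) and $e\ge e_\ell$ give the lower bound in (ii).

For the upper bounds, apply Proposition 2.4 with $\rho=s'\rho_*$, where $s'>\max(s,1)$. Removing the periodic bonds lowers the energy. Mixing the state with the vacuum gives $e(s\rho_*)\le\gamma\rho_*^2(s\,\mathfrak p(s')+o(1))$. Letting $s'\downarrow\max(s,1)$ proves (ii).

If we regard the trial state as a state on $\mathbb Z^3$, its energy increases by at most $C\rho L^2$. Taking $\rho=\rho_*$ and $L\to\infty$ proves (i). Statement (iii) follows from (i) and (3.4).

Finally, $E_N$ is non-positive and non-decreasing in $U_-$, and $E_N\ge Ne_*\to0$ as $U_-\uparrow U_c$. Hence $E_N=0$ for $U_-\ge U_c$. ∎

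## 4 A-priori bounds

Fix a site $x$ and put $r_j=\langle x-y_j\rangle$. We call particle $j$ *near* if $r_j\le d$, and *far* otherwise. Set
$$\eta(x)=\sum_{j\text{ near}}r_j^{-1},\qquad d_1=\max(d,1),\qquad r_0=gM^{1/10},\qquad \omega=gd^{-3/2}d_1^{-1/2}.$$
Note that $\omega\le\min(gd^{-2},M^{-1/2})$. We say that $Y$ is *regular at $x$* if the following conditions hold, with a fixed, sufficiently large $K$ in the symbol $\lessapprox$.

* **(R1)** For every $y$, the ball of radius $d_1$ around $y$ contains $\lessapprox(d_1/d)^3(1+|y-x|/\ell)$ particles.
* **(R2)** At most $m_0$ particles have $r_j\le r_0$.
* **(R3)** $|\sum_{\rm far}\sigma_ju_j(x)|\lessapprox M^{-1/2}$, and $|\sum_{\rm far}\sigma_j\nabla u_j|\lessapprox\omega$ on every bond at $x$.

Removing one or two particles preserves these conditions, up to an increase of $K$. They imply that the number of near particles is $\lessapprox1$, and that
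$$g\eta\le gm_0+M^{-1/20},\qquad \sum_{\rm far}\frac{e^{-cr_j/\ell}}{r_j^{k}}\lessapprox d^{-3}\times\begin{cases}\ell^{3-k},&k=1,2,3,\\ 1/d_1,&k=4.\end{cases}\tag{4.1}$$

### 4.1 The ground state in a cube

**Lemma 4.1.** *Assume the hypotheses of Proposition 2.5, and assume that the proposition holds for all smaller sides. Let $\Psi$ be the normalized ground state of $H^b$, and suppose that its energy satisfies $E\le\ell^3\mathcal B(t)$. Define $u$ as in (N), with $\rho=n/\ell^3$. Then, under $|\Psi|^2$, the configuration is regular at every site with probability at least $1-M^{-50}$.*

*Proof.* Note that $n\lessapprox M$ and $E\lessapprox\ell^{-2}$. In this proof, $\mathbb E$ refers to the ground state. Let $R(x)=r+|x-x_0|$ with $1\le r\le C\ell$.

*Step 1: inhomogeneous fields.* Let $\beta$ be a positive combination of powers $R^{-k}$ with $0\le k\le2$, and let $|b'_\sigma|+R|\nabla b'_\sigma|\le\beta$. We claim that
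$$H^{b+b'}\ge-C\sum_i\big(\beta(x_i)^2+gR(x_i)^{-3+3\alpha}\big).\tag{4.2}$$
By (2.6), we may absorb $b$ into $b'$ by adding $CB$ to $\beta$.

Partition $\Lambda$ into the maximal dyadic cubes of side $s\le\ell/2$ for which either $s=1$, or both $s\le\min R$ and $\max\beta^2\le gs^{-3+3\alpha}$. On each such cube, $\beta$ is comparable to a constant. Maximality gives
$$gs^{-3+3\alpha}\le C(\beta^2+gR^{-3+3\alpha})$$
on the cube. Indeed, either $R\le Cs$ there, or the parent cube satisfies the condition on $R$ and violates the one on $\beta$. Now remove the bonds between the cubes using (3.2), and apply (3.1) in each cube. A single site has no bonds, so no condition on $\beta$ is needed when $s=1$. This proves (4.2).

We will combine (4.2) with the eigenvalue equation. Let $|\nabla_iF|$ be the largest change of a function $F$ when particle $i$ moves to a neighbouring site. If $|\nabla_iF|\le1$, then
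$$\langle e^F\Psi,(H^b-E)e^F\Psi\rangle=\sum_{X\sim X'}\big(e^{F(X)}-e^{F(X')}\big)^2\Psi(X)\Psi(X')\le C\,\mathbb E\Big[e^{2F}\sum_i|\nabla_iF|^2\Big].\tag{4.3}$$

*Step 2: small clusters.* By Lemma 2.1(e), we can solve $\nabla^*b'=-\tau(R^{-2}-\overline{R^{-2}})$ with $\beta=C\tau/R$. For a small constant $\tau$ and small $g_0$, (4.2) becomes the Hardy inequality
$$H^b\ge c\sum_iR(x_i)^{-2}-Cn\ell^{-2}.$$
Condition (R2) is empty if $r_0<1$. Otherwise take $r=r_0$, $r_1=gM^{1/5}$ and $F=\theta\sum_i\log_+(r_1/R(x_i))$, with a small constant $\theta$. Then (4.3) gives
$$\mathbb E\Big[e^{2F}\Big(\frac c2\sum_iR(x_i)^{-2}-M^{1+K\alpha}\ell^{-2}\Big)\Big]\le0 .$$
Where $F>0$, the sum is at least $r_1^{-2}=M^{8/5}\ell^{-2}$. Hence $\mathbb E e^{2F}\le2$. So (R2) fails at $x_0$ with probability at most $2(M^{1/10}/2)^{-2\theta m_0}$, which is below $M^{-60}$ for large $m_0$.

*Step 3: linear statistics.* Let $r\ge d_1$, and let $w$ be supported in $|x-x_0|\le r$, with $|w|+r|\nabla w|\le1$. Fix $\sigma$ and put $S=\sum_{i:\sigma_i=\sigma}(w(x_i)-\bar w)$. With a constant $A\ge1$ to be chosen, set
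$$\tau=A^{-1}(d/r)^{3/2},\qquad F_0=\tau^2r^2R^{-4}+gR^{-3+3\alpha}.$$
Lemma 2.1(e) provides fields with
$$\nabla^*b'_{\sigma'}=-\tau r^{-2}(w-\bar w)\delta_{\sigma,\sigma'}-A(F_0-\bar F_0),\qquad \beta=C\tau rR^{-2}+CAgR^{-2+3\alpha}.$$
If $A^2g\le1$, then $\beta^2\le CF_0$, with $C$ independent of $A$. So (4.2) yields
$$H^b\ge\tau r^{-2}S+(A-C)\sum_iF_0(x_i)-An\bar F_0 .$$
Here $n\bar F_0\le C\rho\tau^2r+Cng\ell^{-3+3\alpha}\lessapprox r^{-2}$.

Apply (4.3) with $F=\tau S$, for which $|\nabla_iF|^2\le CF_0(x_i)$. For $A$ large we obtain $\mathbb E[e^{2\tau S}(\tau S-M^{K\alpha})]\le0$, where we may take $K\ge1$. Hence $\tau S\ge2M^{K\alpha}$ has probability at most $\exp(-M^\alpha)$. The same applies to $-w$. Therefore
$$|S|\lessapprox(r/d)^{3/2}\tag{4.4}$$
outside an event of probability $2\exp(-M^\alpha)$.

*Step 4: conclusion.* Condition (R1) follows from (4.4) with $r=4d_1$.

For (R3), recall that $u(x,\cdot)$ has zero sum, so that $\phi=u(q-\bar q)$. Decompose $u(x,\cdot)$ with a Lipschitz dyadic partition of unity around $x$, on the scales $d_1\le r\le C\ell$. By Lemma 2.1(a) and (4.4), the piece of scale $r$ contributes $\lessapprox gr^{-1}(r/d)^{3/2}$ to $\phi(x)$. Similarly, it contributes $\lessapprox gr^{-2}(r/d)^{3/2}$ to $\nabla\phi$. The sums over $r$ are $\lessapprox M^{-1/2}$ and $\lessapprox\omega$.

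If $d\ge1$, the innermost piece is treated separately. It contains the terms of all near particles. By (R1), its remaining terms, including the one from $\bar q$, are $\lessapprox g/d$ and $\lessapprox g/d^2$, respectively. This proves (R3). We have used only $O(\ell^3\log\ell)$ functions $w$, so a union bound finishes the proof. ∎

### 4.2 The trial state

We return to the state (2.2) and put $m(x)=\frac\rho2(J_+(x)^2-J_-(x)^2)$. In this setting $\rho\lessapprox M^{-2}$ and $d\asymp M^{2/3}$.

**Lemma 4.2.** *With probability at least $1-M^{-50}$, the configuration is regular at $0$ and $|J_\sigma(x)-\psi_\sigma(x)|\le M^{-50}$ for $|x|\le1$. Moreover,*
$$\mathbb E\big[m(0)(W_1q)(0)\big]\lessapprox M^{-51/10}.\tag{4.5}$$

*Proof.* Fix an even integer $p\ge100/\alpha$, and take $m_0\ge10p$.

*Step 1: particle numbers.* Since $J_\sigma\le C$, iterating (2.4) bounds the $k$-point correlation functions by $(C\rho)^k$. A set of $V$ sites therefore contains at least $k$ particles with probability at most $(C\rho V)^k/k!$. So (R1) and (R2) fail at a given site with probability at most $M^{-m_0}$.

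For $w\ge0$ and every fixed $k$, we also obtain
$$\Big\|\sum_jw(y_j)\Big\|_{L^k}\le C_k(\rho\|w\|_1+\|w\|_\infty),\qquad \Big\|\sum_xw(x)\eta(x)^2\Big\|_{L^k}\lessapprox d(\rho\|w\|_1+\|w\|_\infty).\tag{4.6}$$
The second bound follows from the first. Indeed, $\eta^2$ is at most $\sum_{\rm near}r_j^{-2}$ times the number of near particles, and this number has an exponential tail beyond $M^{K\alpha}$.

By (4.6) and Lemma 2.1(f), $\mathcal E\le Cg\eta+\mathcal E'$ with $\|\mathcal E'(x)\|_{L^k}\lessapprox M^{-2/5}$. If $\Theta(x)=0$, then $\sum_j\tilde u(y-y_j)>1/2$ for some $y$ with $|y-x|\le\ell M^\alpha$. In view of (4.1), this has probability at most $M^{4-m_0}$.

*Step 2: long wavelengths.* Let $\mu(y)=\exp(-\rho^{3\alpha}|y|/\ell)$, and define
$$Q=\sum_y\mu(y)\zeta_c(y)^2,\qquad F_1=\chi(\mu\zeta_c),\qquad c_j^2=\sum_y\mu(y)\chi(y-y_j)^2\le1 .$$
We apply (2.4) to $F=\sigma F_1(x)Q^k$.

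On the left side, removing particle $j$ changes $F_1(y_j)$ by at most $c_j^2$ and $\sqrt Q$ by at most $c_j$. Also $|F_1(y_j)|\le c_j\sqrt Q$ and $\sum_j\sigma_jF_1(y_j)=\sum\mu\zeta\zeta_c\ge Q$. Therefore
$$\mathbb EQ^{k+1}\le C_k\,\mathbb E\Big[(1+Q)^k\sum_jc_j^2\Big]+\mathbb E\big[Q^k\langle m,F_1\rangle\big].$$

On the right side, Lemma 2.3 gives $m=-\rho\Theta\sinh(2\chi\zeta_c)+O(\rho\mathcal E)$. Young's inequality and Lemma 2.1(f) give
$$\|\mu^{1/2}\chi\zeta_c\|_2\le C\ell\sqrt Q,\qquad \|\mu^{-1/2}(F_1-\mu\chi\zeta_c)\|_2\le C\rho^{3\alpha}\ell\sqrt Q .$$
We drop the non-positive term $-\rho\sum\mu\Theta\,(\chi\zeta_c)\sinh(2\chi\zeta_c)$ and use $\rho\ell^2=\rho^{-2\alpha}$. This gives
$$\langle m,F_1\rangle\le\tfrac12Q+C\rho^2\ell^2\sum_x\mu(x)\mathcal E(x)^2 .$$
By Step 1, both the last term and $\sum_jc_j^2$ are $\lessapprox M^{1/5}$ in every $L^k$. Hölder's inequality now gives
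$$\|Q\|_{L^k}\lessapprox M^{1/5},\qquad \|(\chi\zeta_c)(0)\|_{L^k}\le\|\mu^{-1/2}\chi\|_2\,\|\sqrt Q\|_{L^k}\lessapprox M^{-3/10}.\tag{4.7}$$

It follows that the truncation is rarely active. By (4.6), $|\nabla\zeta|\lessapprox M^{-2}$ throughout $|y|\le\ell$, outside an event whose probability is smaller than any power of $1/M$. If in addition $|\zeta(0)|>1/(2\ell)$, then $|\zeta_c|\ge1/(4\ell)$ on a ball of radius $M^{1-K\alpha}$. This forces $Q\ge M^{1/2}$, which is equally improbable by (4.7).

We now use translation invariance, $\|\chi\|_\infty\le1/(2\ell)$, and the decay of $\chi$ beyond distance $\ell M^\alpha$. Outside an event of probability $M^{5-m_0}$, we have
$$|J_\sigma(x)-\psi_\sigma(x)|+|\chi(\zeta-\zeta_c)(x)|\le M^{-50}\qquad(|x|\le1).\tag{4.8}$$

*Step 3: linear statistics.* Put $\varsigma=m+2\rho\phi$. When (4.8) holds, $|\phi(0)|\le C$ and $|\varsigma|\le C\rho(\phi^2+\sum_ju_j^2+M^{-50})$ at the origin. In any case $|\varsigma|\le C\rho\ell^2$. From (4.7) and Step 1, we conclude that
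$$|\varsigma|\le C\rho(\eta^2+\varsigma'),\qquad \|\varsigma'(x)\|_{L^p}\lessapprox M^{-3/5}.\tag{4.9}$$

Given $w$, let $S=\langle w,q\rangle$ and $w'=(1+2\rho u)^{-1}w=(1-T)w$. By Lemma 2.1(c), every $\ell^k$-norm of $w'$ is at most twice that of $w$. Equation (2.4) gives
$$\mathbb E\big[\langle w',q\rangle S^{p-1}\big]=\frac\rho2\sum_{x,\sigma}\sigma w'(x)\,\mathbb E\big[J_\sigma(x)^2(S+\sigma w(x))^{p-1}\big].$$
Since $\langle w',q-m\rangle=S-\langle w',\varsigma\rangle$, this implies
$$\mathbb ES^p\le\mathbb E\big|\langle w',\varsigma\rangle S^{p-1}\big|+C_p\rho\|w\|_2^2\,\mathbb E(|S|+\|w\|_\infty)^{p-2}.$$
With (4.6) and (4.9), we arrive at
$$\|S\|_{L^p}\lessapprox\sqrt\rho\,\|w\|_2+\|w\|_\infty+\rho M^{-3/5}\|w\|_1 .\tag{4.10}$$

For the far parts of $u$ and $\nabla u$, the right side of (4.10) is $\lessapprox M^{-1/2}$ and $\lessapprox\omega$, respectively. Markov's inequality gives (R3).

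Finally, the correlation bounds give $\|\eta(0)\|_{L^3}\lessapprox M^{-2/3}$. With (4.9) and (4.10), we get $\|\varsigma(0)\|_{L^{3/2}}\lessapprox M^{-13/5}$ and $\|(W_1q)(0)\|_{L^3}\lessapprox M^{-5/2}$. Since $\mathbb E[\phi(0)(W_1q)(0)]=L^{-3}\mathbb E\langle q,uW_1q\rangle\ge0$, this proves (4.5). ∎

## 5 Computation of the energy

Both propositions rest on the same pointwise expansion. At a site $x$, define $\vartheta=M^{-1/2}+g\eta$ and
$$\Phi_1=g^2d^{-2}(d^{-2}+\eta^2),\qquad \Phi_2=g^2\sum_{j\ne k\text{ near}}r_j^{-2}r_k^{-2},$$
$$P_0=\sum_jW_ju_j-\frac12\sum_{x'\sim x}\sum_{j\ne k}\sigma_j\sigma_k\nabla u_j\nabla u_k .$$
Summation by parts gives
$$\sum_xP_0(x)=\sum_j(Wu)(y_j,y_j)-\sum_{j\ne k}\sigma_j\sigma_k(Du^2)(y_j,y_k).\tag{5.1}$$
We abbreviate $\kappa=\rho^{-2}\mathcal B(g\rho)-\gamma$ and $\psi=\psi_\sigma$. In the setting (N), the constants $C$ of this section do not depend on $C_0$, $C_1$ or $m_0$.

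**Lemma 5.1.** *If $Y$ is regular at $x$, then at this site*
$$\tfrac12\le\psi\le2,\qquad|\phi|+|\psi-1|\lessapprox\vartheta,\qquad|\psi^2-1+2\sigma\phi|\lessapprox\vartheta^2,\tag{5.2}$$
$$|P_2|\le C\Phi_2+M^{K\alpha}\Phi_1,\qquad|\psi^2P_2-P_0|\lessapprox\vartheta(\Phi_1+\Phi_2).\tag{5.3}$$
*If $y_j=x$, let $\vartheta_j$ be the value of $\vartheta$ for $Y\setminus j$. Then*
$$|\epsilon_j|\le\frac{Cg^2}{\delta(x)}+M^{K\alpha}\frac{g^2}\ell,\qquad\big|\psi^2\epsilon_j+(Wu)(x,x)-\kappa\big|\le\frac{Cg^2}{\delta(x)}+M^{K\alpha}\frac{g^2\vartheta_j}\ell.\tag{5.4}$$

*Proof.* By (R3) and (4.1), $|\phi|\le Cg\eta+M^{-1/2+K\alpha}$ and $\sum_ju_j^2\le C(g\eta)^2+M^{-1+K\alpha}$. Both are small, and $\log\psi=-\sigma\phi+O(\sum_ju_j^2)$. This gives (5.2).

For (5.3), first note that $\sum_j|W_ju_j|\lessapprox g^2\ell^{-2}(\eta^2+\ell d^{-3})\le\Phi_1$ and $|f_j-1|\le C\vartheta$. Next, fix a bond at $x$ and put $\xi_j^0=-\sigma\sigma_j\nabla u_j$, so that $\xi_j=\xi^0_j/f_j$.

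For a set of particles, write $\Pi=\prod(1+\xi_j)$ and $\mathcal F=\Pi-1-\sum\xi_j$. Then
$$\mathcal F_{\rm all}=\mathcal F_{\rm near}+\mathcal F_{\rm far}+(\Pi_{\rm near}-1)(\Pi_{\rm far}-1).$$
For the far particles, (R3) and (4.1) give
$$\Big|\sum\xi_j^0\Big|\lessapprox\omega,\qquad\sum\xi_j^2\lessapprox\omega^2,\qquad\sum|\xi_j-\xi_j^0|\lessapprox g^2d^{-3}\le\omega M^{-1/2}.$$
We expand $\log\Pi_{\rm far}$ to second order. This shows that $\Pi_{\rm far}-1$ equals $\sum\xi_j^0$ up to an error $\lessapprox\omega M^{-1/2}$, and that $\mathcal F_{\rm far}$ equals $\sum_{j<k}\xi^0_j\xi^0_k$ up to an error $\lessapprox\omega^2M^{-1/2}$. The last sum is itself $\lessapprox\omega^2$ in absolute value.

For the near particles, $\sum|\xi_j|\le Cg\min(\eta,\eta^2)\le1$. Expanding the product gives
$$\Pi_{\rm near}-1=\sum\xi^0_j+O(g\eta\cdot g\eta^2),\qquad\mathcal F_{\rm near}=\sum_{j<k}\xi_j^0\xi_k^0+O(g\eta\,\Phi_2).$$
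Since $\omega\le gd^{-2}$, these estimates prove (5.3).

For (5.4), put $\tau=\sigma\sigma_j$, $\Delta=gG_0-u(x,x)$ and $f^0=1-g_\tau G_0$. The scattering relation $v_\tau f^0=g_\tau$ gives
$$f_j(x)=f^0-\gamma G_0+\tau\Delta,\qquad\epsilon_jf_j(x)=(-\gamma+\tau g_\tau\Delta)/f^0 .$$
By Lemma 2.1(d), $\epsilon_jf_j(x)^2=-\gamma+g\Delta+O(g^2/\delta(x))$, which proves the first bound. For the second, use $g\Delta+(Wu)(x,x)=g^2G_0-(Du^2)(x,x)$, Lemma 2.1(d), and (5.2) for $Y\setminus j$. ∎

### 5.1 Proof of Proposition 2.4

By Lemma 2.3 and translation invariance,
$$\rho'=\frac\rho2\sum_\sigma\mathbb EJ_\sigma(0)^2,\qquad L^{-3}\langle\Psi,H\Psi\rangle=\frac\rho2\sum_\sigma\mathbb E\big[J_\sigma(0)(h_\sigma J_\sigma)(0)\big].$$
On allowed configurations, these integrands, as well as $Wq$ and $P_0$, are bounded by $M^{10}$. The exceptional event of Lemma 4.2 is therefore negligible. On its complement we replace $J_\sigma$ by $\psi_\sigma$ and apply Lemmas 2.2 and 5.1.

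The correlation bounds of Section 4.2 give
$$\mathbb E\vartheta\lessapprox M^{-1/2},\qquad\mathbb E\sum_{j:y_j=0}\vartheta_j\lessapprox\rho M^{-1/2},\qquad\mathbb E\big[\vartheta(\Phi_1+\Phi_2)\big]\lessapprox M^{-1/2}d^{-4}.$$
Hence $|\rho'/\rho-1|\lessapprox M^{-1/2}$. Up to an error $O(\rho^2/\ell+M^{-31/6+K\alpha})$, the energy per site is
$$\mathbb E[m(0)(Wq)(0)]+\rho\rho'\big(\kappa-(Wu)(0,0)\big)+\rho\,\mathbb EP_0(0).$$
By (5.1) and (2.4), $\mathbb EP_0(0)=\rho'(Wu)(0,0)-\mathbb E[m(0)(Du^2q)(0)]$. The last display therefore equals
$$\rho\rho'\kappa+\mathbb E[m(0)(W_1q)(0)].$$
The proposition follows from (4.5), since $\rho^2/\ell=\rho^{5/2+\alpha}$. ∎

### 5.2 Proof of Proposition 2.5

We argue by induction on $\ell$; for $\ell=2$ the induction hypothesis is empty. Let $\Psi$ be the ground state of $H^b$, with energy $E$. We may assume $E\le\ell^3\mathcal B(t)$, since otherwise (2.7) is clear. Then Lemma 4.1 applies, with $\rho=n/\ell^3$.

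We first split off part of the external field. Put
$$V_\sigma=\nabla^*b_\sigma,\qquad\tilde V=\frac1n\sum_i\sigma_iV_{\sigma_i},\qquad V_0=T\tilde V,\qquad V'_\sigma=V_\sigma-\sigma V_0 .$$
All these functions have zero sum, and
$$V_0=2\rho u(\tilde V-V_0).\tag{5.5}$$
Let $\mathsf G=(D+\ell^{-2})^{-1}$. We use the norms
$$\|V\|_{\rm K}=\|\mathsf G|V|\|_\infty,\qquad\|V\|_{-1}^2=\langle|V|,\mathsf G|V|\rangle\le\|V\|_{\rm K}\|V\|_1 .$$
We have $|V_\sigma|\le CB$ on the boundary of $\Lambda$ and $|V_\sigma|\le CB/\ell$ in the interior. By Lemma 2.1,
$$\|V'_\sigma\|_\infty\le CB,\quad\|V'_\sigma\|_1\le CB\ell^2,\quad\|V'_\sigma\|_{\rm K}+g^{-1}\|uV'_\sigma\|_\infty\le CB\ell\lessapprox M^{-1/2}.\tag{5.6}$$

Fix $i$ and $\sigma=\sigma_i$. Fix also a configuration $Y$ of the other particles that is regular at every site, and let $\varphi=\Psi(\cdot,Y)$. With $P=P_1+P_2$, Lemma 2.2 gives
$$\langle\varphi,(h_\sigma+V_\sigma)\varphi\rangle=\mathcal D+\langle\varphi,\sigma(Wq+V_0)\varphi\rangle+\langle\varphi,(P+V'_\sigma)\varphi\rangle,\tag{5.7}$$
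$$\mathcal D=\sum_{\text{bonds }xx'}\psi(x)\psi(x')\,|\nabla(\varphi/\psi)|^2 .$$

*Step 1: replacing $P+V'_\sigma$ by its mean.* Let $[V]=\langle\psi,V\psi\rangle/\|\psi\|^2$. Split $\varphi/\psi$ into a constant and a function $\varphi'$ with $\sum\psi^2\varphi'=0$. By (5.2) and the Poincaré inequality, $\langle\varphi',\mathsf G^{-1}\varphi'\rangle\le C\mathcal D$. Since $|V|\le\|V\|_{\rm K}\mathsf G^{-1}$ as forms, we obtain
$$|\langle\varphi,(V-[V])\varphi\rangle|\le C\|V\|_{\rm K}\mathcal D+C\ell^{-3/2}\|V\|_{-1}\mathcal D^{1/2}\|\varphi\|,\tag{5.8}$$
$$\langle\varphi,|V|\varphi\rangle\le C\|V\|_{\rm K}\mathcal D+C\ell^{-3}\|V\|_1\|\varphi\|^2 .\tag{5.9}$$
These inequalities take the place of (2.4). The second also holds on a subcube, with its own side length and norms.

We express the errors through
$$\Gamma=g^2\sum_{j\ne k}\frac{1(\langle y_j-y_k\rangle\le2d)}{\langle y_j-y_k\rangle^2},\qquad\Gamma'=\Gamma+M^{-1/3},\qquad\Sigma=g^2\sum_j\frac1{\delta(y_j)} .$$
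For $1\le s\le2d$, (R1) and (4.1) give
$$\Big\|\sum_jr_j^{-2}1(r_j\le s)\Big\|_{\rm K}\lessapprox\frac sg,\qquad\Big\|\sum_jr_j^{-2}1(r_j\le s)\Big\|_1\lessapprox Ms .\tag{5.10}$$
For dyadic $s$, let $\Phi_{2,s}$ collect the terms of $\Phi_2$ with $s/2<\max(r_j,r_k)\le s$. Then
$$\|\Phi_{2,s}\|_{\rm K}\lessapprox g/s,\quad\|\Phi_{2,s}\|_1\le Cs\Gamma,\qquad\|\Phi_1\|_{\rm K}\lessapprox g/d,\quad\|\Phi_1\|_1\lessapprox dM^{-1/3}.\tag{5.11}$$
Using (5.3) and (5.4), we split $P=P^a+P^b+P^c$ as follows.

The boundary part satisfies $|P^a|\le Cg^2\sum_j\delta(y_j)^{-1}1_{y_j}$, so $\|P^a\|_1\le C\Sigma$. Near particles contribute at most $Cg$ to $\|P^a\|_{\rm K}$. By (R1), far particles with $\delta(y_j)\le\ell M^{-1/10}$ contribute $\lessapprox gM^{-1/10}$, and the others contribute $\lessapprox M^{-9/10}$. We apply (5.9).

The part $P^b$ is bounded by $C$ times the terms of $\Phi_2$ with $r_j,r_k\le r_0$, and vanishes if $r_0<1$. By (R2), $|P^b|\le Cm_0g^2\sum_jr_j^{-4}1(r_j\le r_0)$. Also $\|P^b\|_1\le Cr_0\Gamma$. We apply (5.9) on subcubes of side $\ell_1\asymp\ell M^{-1/50}$. Since $g\sum_{r_j\le C\ell_1}r_j^{-1}\le1$, we have $\|P^b\|_{\rm K}\le Cm_0g$ on each of them. Hence
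$$\langle\varphi,|P^b|\varphi\rangle\le Cm_0g\,\mathcal D+C\ell^{-3}gM^{4/25}\Gamma\|\varphi\|^2 .$$

The remainder satisfies
$$|P^c|\lessapprox\Phi_1+\sum_{s>r_0}\Phi_{2,s}+g^2\ell^{-1}\sum_j1_{y_j}.$$
The last term has $\|\cdot\|_{\rm K}\lessapprox1/M$ and $\|\cdot\|_1\lessapprox g$. With (5.11), we get $\|P^c\|_{\rm K}\lessapprox M^{-1/10}$ and $\|P^c\|_{-1}^2\lessapprox g\Gamma'$. We apply (5.8) to $P^c$ and, using (5.6), to $V'_\sigma$.

For small $g_0$, these estimates add up to
$$\langle\varphi,(P+V'_\sigma)\varphi\rangle\ge-\tfrac12\mathcal D+\Big([P+V'_\sigma]-CB^2-C\ell^{-3}(g+\Sigma+gM^{1/5}\Gamma)\Big)\|\varphi\|^2 .\tag{5.12}$$

*Step 2: evaluating the mean.* Since the number of near particles is $\lessapprox1$, we have
$$\eta^3\lessapprox\sum_{\rm near}r_j^{-3},\qquad \eta\,\Phi_2\lessapprox g^2\sum_{j\ne k\text{ near}}r_j^{-3}r_k^{-2}.$$
This gives $\|\eta\|_3^3\lessapprox M$ and $\|g\eta(\Phi_1+\Phi_2)\|_1\lessapprox g\Gamma'$. Together with (5.11), we obtain
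$$\|\vartheta(\Phi_1+\Phi_2)\|_1\lessapprox gM^{1/6}\Gamma',\qquad\frac{g^2}\ell\sum_j\vartheta_j\lessapprox g\Gamma',\qquad\big|\ell^{-3}\|\psi\|^2-1\big|\lessapprox M^{-1/2}.$$
By (5.6), $\|V'_\sigma\|_3\le CB\ell^{2/3}$. Hölder's inequality gives
$$\|V'_\sigma\vartheta^2\|_1\lessapprox B\ell^2/M+B\ell^{2/3}g^2M^{2/3}\lessapprox gM^{-1/6}.$$
Lemma 5.1, (5.1) and $\sum V'_\sigma=0$ now yield
$$\ell^3[P+V'_\sigma]\ge(n-1)\kappa-\sum_{j\ne k}\sigma_j\sigma_k(Du^2)(y_j,y_k)-2\sigma\langle V'_\sigma,uq\rangle-C(g+\Sigma+gM^{1/5}\Gamma).\tag{5.13}$$

*Step 3: summation.* We insert (5.12) and (5.13) into (5.7) and sum over $i$ and $Y$. For irregular $Y$ we set $\mathcal D=0$. The resulting inequality then holds with an error $M^{20}\|\varphi\|^2$. By Lemma 4.1, these errors total less than $g\ell^{-3}$.

Let $\mathcal D_{\rm tot}$ be the sum of all the terms $\mathcal D$. From now on, $q$, $\Gamma$ and $\Sigma$ refer to all $n$ particles. By (5.6), this changes the field term in (5.13) by at most $Cg$.

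The field terms cancel, because by (5.5)
$$\sum_i\sigma_iV_0(x_i)-\frac2{\ell^3}\sum_i\sigma_i\langle V'_{\sigma_i},uq\rangle=\langle V_0-2\rho u(\tilde V-V_0),q\rangle=0 .$$

The pair terms have the kernel $W-(n-2)\ell^{-3}Du^2=W_1+2\ell^{-3}Du^2$. This operator is non-negative, and its diagonal is at most $Cg\ell^{-3}$. Its sum against $\sigma_i\sigma_j$ over $i\ne j$ is therefore at least $-Cng\ell^{-3}$. Since $|\kappa|\le Cg^2$, we arrive at
$$E\ge\tfrac12\mathcal D_{\rm tot}+n\rho\kappa-Cn(g\ell^{-3}+B^2)-C\rho\,\big\langle\Psi,(\Sigma+gM^{1/5}\Gamma)\Psi\big\rangle .$$

Both $\Sigma$ and $\Gamma$ are sums of one-particle potentials, so (5.9) applies once more. We use (5.10), together with $\|1/\delta\|_{\rm K}\le C\ell\log\ell$ and $\|1/\delta\|_1\le C\ell^2\log\ell$. Up to the negligible contribution of irregular configurations,
$$\langle\Psi,\Gamma\Psi\rangle\lessapprox gd\,\mathcal D_{\rm tot}+M^{-1/3},\qquad\langle\Psi,\Sigma\Psi\rangle\le Cg^2\log\ell\,\big(\ell\,\mathcal D_{\rm tot}+n/\ell\big).$$
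Since $g\rho\lessapprox\ell^{-2}$, the resulting multiples of $\mathcal D_{\rm tot}$ have coefficients $\lessapprox1/M$, and they are absorbed by $\frac12\mathcal D_{\rm tot}$. The remaining terms are at most $Cn(g\ell^{-3}+gt\log\ell/\ell)$.

As $n\rho\kappa=\ell^3\mathcal B(t)-\gamma n^2/\ell^3$, this proves (2.7). The constants $C_0$, $C_1$ and $m_0$ of the induction hypothesis entered only through the required smallness of $g_0$. We can therefore take $C_0$ to be the constant just obtained, and the induction closes. ∎

## A Proof of Lemma 2.1

Let $\nu(ds)=\frac2\pi\sqrt{(1-s)/s}\,ds$ on $(0,1)$. Both $\nu$ and $4s\,\nu$ are probability measures, and
$$\hat u(\lambda)=g\int\frac{\nu(ds)}{\lambda+4g\rho s},\qquad\lambda\hat u(\lambda)^2=g^2\int\frac{4s\,\nu(ds)}{\lambda+4g\rho s},$$
$$\frac{2\rho\hat u(\lambda)}{1+2\rho\hat u(\lambda)}=\int_0^1\frac{4g\rho s}{\lambda+4g\rho s}\,\frac{ds}{\pi\sqrt{s(1-s)}} .$$
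Since $z(D+z)^{-1}$ is a Markov kernel for $z>0$, the last formula proves (c). The first shows that $W/g$ is an average of such kernels with $z\lessapprox\ell^{-2}$. Part (b) follows from $\lambda(\hat u+\rho\hat u^2)=g$.

The heat kernel on $\mathbb Z^3$ satisfies the standard bounds
$$|\nabla^kp_\tau(x)|\le C(1+\tau)^{-(3+k)/2}\exp\Big(-c\min\Big\{\frac{|x|^2}{1+\tau},|x|\Big\}\Big),\qquad k\le2,$$
which follow by shifting the contour in its Fourier integral. The heat kernels on the cube and on the torus are sums over images. On the cube, for $\tau\ge\ell^2$, the eigenfunction expansion gives $|\nabla^k(p^\Lambda_\tau-\ell^{-3})|\le C\ell^{-3-k}e^{-c\tau/\ell^2}$.

Consider the resolvent $(D+z)^{-1}$ with the constant mode removed in (N), and the resolvent $(D+\ell^{-2}+z)^{-1}$ in (P). Integrating over $\tau$ bounds their $k$-th differences by $C\langle x-y\rangle^{-1-k}e^{-c|x-y|/\ell}$, uniformly in $z\ge0$.

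Their diagonal values differ from $\int(\hat D+z)^{-1}$ by $O(1/\delta(y))$. Indeed, all images lie at distance at least $\delta(y)$, while the times $\tau\ge\ell^2$, the constant mode and the mass $\ell^{-2}$ each contribute $O(1/\ell)$. Also $0\le G_0-\int(\hat D+z)^{-1}\le C\sqrt z$. This proves (a), (d) and the first claim of (e). In (P) we use in addition that $\ell^{-2}\sum_xu(x,y)^2\le Cg^2/\ell$.

For the rest of (e), extend $F$ evenly to the torus of side $2\ell$ and take $b=\nabla D^{-1}(F-\bar F)$. The bound on $b$ follows by convolving $|F|$ with $\langle x\rangle^{-2}$. To bound $\nabla b(x)$, split $F$ with a Lipschitz cutoff supported within distance $R(x)/2$ of $x$. For the inner part, move one difference onto $F$ and the cutoff. For the outer part, use the kernel bound $\langle x-y\rangle^{-3}$.

For (f), note that $\hat u$ is a Stieltjes function, and hence so is $\hat u^{1/2}$; see [22, Chapter 7]. Thus $\hat u(\lambda)^{1/2}=\int_0^\infty k(\tau)e^{-\tau\lambda}d\tau$ with $k$ non-negative and decreasing. The bound $\hat u\le g/\lambda$ forces $k(\tau)\le C\tau^{-1/2}$. The estimates on $\chi$ and the pointwise estimate on $u_s$ now follow from the heat kernel bounds. Finally,
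$$u_s=\int_0^{2M^{8/5}}(g-W)e^{-\tau D}\,d\tau$$
and $\|W\|_1=g$, which bounds $\|u_s\|_1$. ∎
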